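# VOLUMES OF MODULI SPACES OF INSTANTONS ON A $K3$.

Claude

*Autonomous unpublished manuscript*

## 0. Introduction.

Let $X$ be a $K3$ surface with a hyperkähler metric, and let $G$ be a simple, simply connected complex Lie group with center $Z$. A principal $G/Z$-bundle on $X$ is classified topologically by its flux $w\in H^2(X,Z)$ and its charge $k$. The irreducible anti-self-dual connections on its compact form are parametrized by a hyperkähler orbifold $\mathcal M=\mathcal M_G(w,k)$ of complex dimension $2n$. Here $n=hk-\dim G$, and $h$ is the dual Coxeter number.

For $G=SL_2$ and $w=0$ one gets open subsets of the spaces studied by O'Grady in [O3]. He asked whether these have smooth symplectic models, partly in order to compare their invariants with the predictions of gauge theory. It is now known that his ten-dimensional example is the only singular one among them with a symplectic desingularization [KLS]. So the invariants of $\mathcal M$ should be computed without a smooth compactification. The first invariant is the volume, that is, up to a factorial, Donaldson's polynomial evaluated on a Kähler class:

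$$\text{What is the volume of }\mathcal M_G(w,k)\,?\tag{0.1}$$

In type $A$ the answer comes from moduli of sheaves. See O'Grady [O1] and Friedman–Morgan [FM1] for rank two, [O2, Y] for primitive Mukai vectors, and Perego–Rapagnetta [PR] for the singular spaces. For the other groups there are physical predictions [W, MM] but, as far as we know, no theorem. We answer (0.1) for all $G$ and all $w$. The notation is explained below.

**(0.2) Theorem.** *There exists $k_0=k_0(G)$ such that, if the metric is generic and $k\ge k_0$,*
$$\operatorname{Vol}\mathcal M_G(w,k)=c_G(k)\,\frac{(\operatorname{Vol}X)^n}{n!},\qquad c_G(k)=\ell^{\,b/2-r_s}\prod_{i=0}^r a_i^{-(a_ik-2d_i+1)}.$$
*Equivalently, for every self-dual harmonic two-form $\theta$,*
$$\int_{\mathcal M}\mu(\theta)^{2n}=c_G(k)\,\frac{(2n)!}{2^n\,n!}\,(\theta\cdot\theta)^n .$$
*If $w=0$ and $G\ne E_8$, it is enough that $a_ik\ge 2d_i$ for all $i$.*

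The $a_i$ are the dual Coxeter labels of the affine Dynkin diagram. The middle column below lists the $d_i$: first those with $a_i=1$, then after a semicolon those with $a_i=2$, and so on.

| Type | $d_i$ | $c_G(k)$ |
|---|---|---|
| $A_r$ | $0,2,3,\dots,r+1$ | $1$ |
| $B_r$ | $0,2,4;\ 6,8,\dots,2r$ | $2^{k-2r-1-(r-2)(2k-2r-5)}$ |
| $C_r$ | $0,2,4,\dots,2r$ | $2^{(r-1)(k-2r-1)}$ |
| $D_r$ | $0,2,4,r;\ 6,8,\dots,2r-2$ | $2^{-(r-3)(2k-2r-3)}$ |
| $G_2$ | $0,2;\ 6$ | $2^{11-2k}\,3^{k-7}$ |
| $F_4$ | $0,2;\ 6,8;\ 12$ | $2^{-k}\,3^{23-3k}$ |
| $E_6$ | $0,2,5;\ 6,8,9;\ 12$ | $2^{43-6k}\,3^{23-3k}$ |
| $E_7$ | $0,2;\ 6,8,10;\ 12,14;\ 18$ | $2^{115-14k}\,3^{50-6k}$ |
| $E_8$ | $-4;\ 6,8;\ 12,14;\ 18,20;\ 24;\ 30$ | $2^{233-26k}\,3^{109-12k}\,5^{47-5k}$ |

In every case
$$\sum a_i=h,\qquad \sum(2d_i-1)=\dim G-1.\tag{0.3}$$

Witten [W] relates the Donaldson polynomials of a $K3$ to the gluino condensate of $N=1$ Yang–Mills theory. Our formula gives
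$$c_G(k+1)/c_G(k)=\prod_{i=0}^r\big(a_i|\alpha_i|^2/2\big)^{-a_i},$$
where the $\alpha_i$ are the affine simple roots. This is the $h$-th power of the constant which Davies, Hollowood and Khoze [DHK] found for that condensate.

There are also geometric checks. For $k=6$ the $SL_3$-instantons fill a component of $\mathcal M_{G_2}$, with weight $1/(3\cdot 2)$, and indeed $c_{G_2}(6)=1/6$. For $k=8$ the $\mathrm{Spin}_8$-instantons lie in $\mathcal M_{F_4}$ in the same way, with weight $1/(4\cdot 6)$, and indeed $c_{F_4}(8)=c_{D_4}(8)/24$.

The proof rests on the remark that the volume is the integral of a holomorphic volume form times its conjugate. It can therefore be carried along twistor lines to an elliptic $K3$, and computed on any dense Zariski-open set. There we use the description of bundles by cameral covers, due to Friedman–Morgan–Witten [FMW1, FMW2, FM2] and Donagi [D, DG]. The use of twistor paths is also classical, see [H]. Three things remain to be done:

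- to show that the bundles which escape this description have measure zero;
- to compute the volume of the Prym varieties;
- to compute the volume of the base, which turns out to be the degree of a weighted projective space.

We should say what is not achieved. We obtain no new smooth symplectic variety, and we do not determine the Euler characteristic asked for in [O3]. Donaldson's polynomial is understood as the integral in (0.2), and we do not construct an invariant of arbitrary Riemannian metrics.

**Organization of the paper.**

§1. We show that the normalized volume does not depend on the generic metric, and we pass to an elliptic surface.

§2. Using Jacobi forms we construct a weighted projective space $\mathbf P$ of dimension $n$.

§3. We map $\mathcal M$ to $\mathbf P$, discard a set of measure zero, and identify the remaining fibers.

§4. We compute the volumes of the fibers and of the base, and prove (0.2) for $w=0$.

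§5. We extend the proof to arbitrary flux.

**Notation used throughout the paper.**

We let $(\ ,\ )$ be the invariant form on $\mathfrak g$ for which long roots have square $2$. We fix a maximal torus $T$ of rank $r$, with Lie algebra $\mathfrak h$, Weyl group $W$, roots $\Phi$ and coroot lattice $\Lambda$. We identify $T=\mathfrak h/\Lambda$ by $\exp(2\pi i\,\cdot)$. Then
$$\sum_{\alpha\in\Phi}\alpha(x)^2=2h\,(x,x).\tag{0.4}$$
The charge of a bundle $E$ is $k=c_2(\operatorname{ad}E)/2h$.

We let $\Phi_s$ be the set of short roots, empty if $G$ is simply laced, and $r_s$ the number of short simple roots. We let $\ell\in\{1,2,3\}$ be the ratio of the squares of long and short roots. Thus $(\alpha^\vee,\alpha^\vee)/2$ is $1$ for long $\alpha$ and $\ell$ for short $\alpha$, and $\det\Lambda=|Z|\,\ell^{r_s}$. We set
$$j_s=\frac{2|\Phi_s|}{\ell r},\qquad b=j_sk-2|\Phi_s|,$$
so that $\sum_{\Phi_s}\alpha(x)^2=j_s(x,x)$.

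A hyperkähler metric is *generic* if no non-zero integral class is anti-self-dual. A connection is *irreducible* if its stabilizer is finite. Integrals over an orbifold are weighted by the inverse of the order of the stabilizer. For a self-dual harmonic form $\theta$ and harmonic tangent vectors $a,a'$ we set
$$\mu(\theta)(a,a')=-\frac1{4\pi^2}\int_X(a\wedge a')\wedge\theta .$$
The metric on $\mathcal M$ is the $L^2$ metric divided by $4\pi^2$. Its Kähler forms are the images under $\mu$ of those of $X$.

## 1. Reduction to an elliptic surface.

### 1.1. The volume as a holomorphic invariant.

Choose a compatible complex structure on $X$, with Kähler form $\omega$ and holomorphic two-form $\sigma=\omega_J+i\omega_K$. The Kobayashi–Hitchin correspondence [RS, AB, LT] identifies $\mathcal M$ with the moduli orbifold of $\omega$-stable bundles. It identifies $\mu(\sigma)$ with Mukai's form on $H^1(\operatorname{ad}E)$, up to a universal constant.

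On a hyperkähler manifold of complex dimension $2n$ we have $(\sigma\wedge\bar\sigma)^n=4^n(n!)^2\,d\mathrm{vol}$. Hence
$$c:=\frac{n!\,\operatorname{Vol}\mathcal M}{(\operatorname{Vol}X)^n}=\frac{\int_{\mathcal M}\big(\mu(\sigma)\wedge\overline{\mu(\sigma)}\big)^n}{n!\,\big(\int_X\sigma\wedge\bar\sigma\big)^n}\in[0,\infty].\tag{1.1.1}$$
The first quotient does not involve the complex structure. The second involves $\omega$ only through the set of stable bundles.

### 1.2. Twistor paths.

**(1.2.1) Proposition.** *Let $X,X'$ be $K3$ surfaces with generic hyperkähler metrics, and let $\phi\colon H^2(X,\mathbf Z)\to H^2(X',\mathbf Z)$ be an isometry. For one choice of sign, $c$ takes the same value for $(X,w,k)$ and $(X',\pm\phi(w),k)$.*

**Proof.** Identify the two lattices by $\phi$. Call a real class *irrational* if it is orthogonal to no non-zero integral class. Irrational classes are dense in the three-plane of self-dual classes of a generic metric.

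The space of positive three-planes is connected, and positivity is an open condition. So we can pass from an irrational basis of the first three-plane to an irrational basis of the second in finitely many steps, replacing at each step one vector by a nearby irrational one. Each intermediate three-plane belongs to a marked hyperkähler $K3$ [H, Ch. 7].

Two consecutive three-planes share a two-plane containing an irrational class. By the Torelli theorem this two-plane is the period of a single $K3$ surface with $\operatorname{Pic}=0$, whose marking is determined up to sign. On such a surface all degrees vanish, so stability does not depend on the Kähler class. Now apply (1.1.1). **q.e.d.**

### 1.3. The elliptic surface.

From now on $\pi\colon X\to B=\mathbf P^1$ is an elliptic $K3$ with a section $S_0$, fiber class $F$, twenty-four nodal fibers, and $\operatorname{Pic}X=\mathbf ZS_0\oplus\mathbf ZF$. In particular $S_0$ is the only section. We take the Ricci-flat metric in the class $S_0+mF$, with $m$ large and irrational. This metric is generic.

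**(1.3.1) Lemma.** *Given $k$, there is $m_0$ such that stability of bundles of charge $k$ does not depend on $m\ge m_0$. For such $m$, a stable bundle is semistable on the general fiber of $\pi$.*

**Proof.** A bundle $E$ is stable if and only if $\operatorname{ad}E$ is semistable and no reduction to a maximal parabolic subgroup gives a subsheaf of $\operatorname{ad}E$ of degree zero [AB]. For $m\gg0$ the classes $S_0+mF$ lie in one chamber, adjacent to $F$, for the rank and discriminant of $\operatorname{ad}E$. In that chamber semistability is constant, and it implies semistability on the general fiber. Moreover the degree zero subsheaves of a semistable bundle have $c_1=0$. See [HL, 4.C and 5.3]. **q.e.d.**

Until §5 we assume $w=0$. Since $H^1(X,Z)=0$, each of our bundles lifts to a $G$-bundle, unique up to isomorphism, and the lift has $|Z|$ times as many automorphisms. We will work with $G$-bundles, and multiply by $|Z|$ at the end.

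## 2. The space of spectral data.

### 2.1. Jacobi forms.

The smooth locus of $\pi$ is a group scheme over $B$. Its tensor product $Y$ with $\Lambda$ parametrizes degree zero $T$-bundles on the fibers.

Write the smooth fibers locally as $X_t=\mathbf C/(\mathbf Z+\tau\mathbf Z)$. Near a nodal fiber, $q=e^{2\pi i\tau}$ is a coordinate on $B$. Let $R_j$ be the sheaf on $B$ of $W$-invariant weak Jacobi forms of weight zero and index $j$. Its local sections are the $W$-invariant holomorphic functions $\varphi(t,x)$, $x\in\mathfrak h$, such that
$$\varphi(t,x+\tau\lambda+\lambda')=e^{-\pi ij\left((\lambda,\lambda)\tau+2(\lambda,x)\right)}\varphi(t,x),\qquad\lambda,\lambda'\in\Lambda,$$
and which are holomorphic at $q=0$. They are glued by the usual modular transformation law. The Hodge bundle of $\pi$ is $\mathcal O_B(2)$, so a Jacobi form of weight $-d$ and index $j$ gives a map $\mathcal O_B(2d)\to R_j$.

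Set $R=\bigoplus R_j$, and let $V_j$ be the degree $j$ part of $R_+/R_+^2$.

**(2.1.1) Proposition.**

1. *Locally on $B$, $R$ is a polynomial algebra on generators of degrees $a_0,\dots,a_r$. The quotient $Y/W$ is an open subset of $\operatorname{Proj}R$, containing the whole fiber over $t$ when $X_t$ is smooth.*
2. $\deg V_j=\sum_{a_i=j}2d_i$.
3. *If $G\ne E_8$, then $V_j=\bigoplus_{a_i=j}\mathcal O_B(2d_i)$.*

**Proof.** For smooth fibers, Item (1) is the theorem of Looijenga and Bernstein–Schwarzman [Lo, BS]. Near $q=0$ a basis of $R_j$ is given by the series
$$\sum_{\nu\in W(\lambda+j\Lambda)}q^{(|\nu|^2-|\lambda|^2)/2j}\,e^{2\pi i\nu(x)},\tag{2.1.2}$$
where $\lambda$ runs over the dominant weights of level at most $j$. At $q=0$ these are the ordinary orbit sums $m_\lambda$. So the fiber of $R$ is the polynomial ring $\mathbf C[y,m_{\varpi_1}y^{a_1},\dots,m_{\varpi_r}y^{a_r}]$, and the chart $y\neq0$ of its Proj is $T/W$. This proves (1).

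For $G\ne E_8$, Wirthmüller [Wi] proved that the invariant weak Jacobi forms are freely generated, over the ring of modular forms, by forms of weight $-d_i$ and index $a_i$. This gives (3), and (2) in these cases.

To treat $E_8$, multiply (2.1.2) by $q^{|\lambda|^2/2j}$. The resulting theta functions transform with weight $r/2$ under a representation with finite image, and they are a basis on every smooth fiber. Counting the zeros of their wedge product at the $24$ nodal fibers gives
$$\deg R_j=\sum_\lambda\big(12|\lambda|^2/j-r\big).$$
For $E_8$ one finds:

| $j$ | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|
| number of $\lambda$ | 1 | 3 | 5 | 10 | 15 | 27 |
| sum of their squares | 0 | 6 | 20 | 80 | 170 | 488 |
| $\deg R_j$ | $-8$ | 12 | 40 | 160 | 288 | 760 |

By (1), $R_j$ has the same degree as the degree $j$ part of $\operatorname{Sym}(\bigoplus V_i)$. Solving successively gives $\deg V_j=-8,28,52,76,48,60$, which is (2). **q.e.d.**

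For $E_8$ only the sums in Item (2) will be used.

### 2.2. Sections.

Let
$$\mathcal C=\operatorname{Spec}\bigoplus_jR_j(-jk)\to B,\qquad N_j=V_j^\vee(jk).$$
We assume from now on that *every $N_j$ is globally generated*. This holds for $k\gg0$. If $G\ne E_8$ it holds exactly when $a_ik\ge2d_i$ for all $i$.

Filtering $R$ by the subalgebras generated in degrees at most $j$, we see that $\mathcal C$ is a tower of torsors under the bundles $N_j$. Since $H^1(N_j)=0$, the space $\mathbf A$ of sections of $\mathcal C$ is a tower of affine bundles. It is $\mathbf C^*$-equivariantly isomorphic to $\bigoplus H^0(N_j)$, where $H^0(N_j)$ has weight $j$. Global generation shows that the evaluation map $\mathbf A\times B\to\mathcal C$ is smooth and surjective.

Thus $\mathbf P=(\mathbf A\setminus0)/\mathbf C^*$ is a weighted projective space. By (2.1.1) and (0.3),
$$\dim\mathbf P=n,\qquad\int_{\mathbf P}c_1(\mathcal O(1))^n=\prod_ia_i^{-(a_ik-2d_i+1)}.\tag{2.2.1}$$

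Let $\vartheta$ be the odd theta function, normalized by $\vartheta'(0)=1$, and put
$$\Theta(x;z)=\prod_{\alpha>0}\vartheta(\alpha(x))^2\big(\wp(z)-\wp(\alpha(x))\big).$$
By (0.4), $\Theta$ is a section of $\mathcal O_X(|\Phi|S_0)\otimes\pi^*R_{2h}$. For $x\in Y_t$ it is non-zero on $X_t$, with divisor $\sum_{\alpha\in\Phi}[\alpha(x)]$. Hence every non-zero $s\in\mathbf A$ gives a non-zero section
$$s(\Theta)\in H^0\big(X,\mathcal O_X(|\Phi|S_0+2hkF)\big),$$
which is homogeneous of degree $2h$ in $s$. We call its divisor $C_s$ the *root curve* of $s$.

### 2.3. General sections.

Coroots are primitive in $\Lambda$, so the fixed locus in $Y$ of the reflection $s_\alpha$ is $\{\alpha(x)=0\}$. By Bertini's theorem there is a dense Zariski-open subset $\mathbf P^0\subset\mathbf P$ whose points $s$ have the following properties.

(a) The section $s$ vanishes nowhere, and defines a section $x$ of $Y/W\to B$.

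(b) The section $x$ meets the branch locus of $Y\to Y/W$ only over smooth fibers. It meets it transversally, at points whose stabilizer is generated by one reflection.

(c) The curve $C_s$ is reduced.

Let $\nu\colon\Sigma\to B$ be the pull-back of $Y\to Y/W$. This is the cameral cover: a smooth, possibly disconnected, Galois cover with group $W$. Each branch point is *long* or *short* according to its root.

**(2.3.1) Lemma.** *For $s\in\mathbf P^0$ there are $b$ short branch points, and $2n+2r$ branch points in all. The monodromy of $\nu$ fixes no non-zero vector of $\mathfrak h$.*

**Proof.** The product $\prod_{\alpha\in\Phi_s}\vartheta(\alpha(x))$ has weight $-|\Phi_s|$ and index $j_s$. Evaluated on $s$, it is a section of $\mathcal O_B(b)$ whose zeros are simple and are the short branch points. In the same way the total number is $2hk-2|\Phi|=2n+2r$.

The monodromy group is constant on $\mathbf P^0$ up to conjugacy. So we may assume that, for some $t$, no non-zero weight vanishes at $x(t)$. Suppose $\lambda\ne0$ is an invariant element of the root lattice. Then $t\mapsto\lambda(x(t))$ is a section of $\pi$ different from $S_0$, which is absurd. **q.e.d.**

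## 3. Bundles and their spectral data.

For $s\in\mathbf P^0$, let $J$ be the sheaf on $B$, in the analytic topology, of $W$-equivariant holomorphic maps from $\Sigma$ to $T$. Its Lie algebra is $\mathfrak a=(\nu_*\mathcal O_\Sigma\otimes\mathfrak h)^W$. This section is devoted to the following result.

**(3.0.1) Proposition.** *After shrinking $\mathbf P^0$, there are an open subset $\mathcal M^0\subset\mathcal M$ whose complement has measure zero, and a holomorphic map $\rho\colon\mathcal M^0\to\mathbf P^0$, with the following property. Each fiber of $\rho$ is a torsor under $H^1(B,J)$. The $G$-bundles $E$ in that fiber satisfy $\operatorname{Aut}E=H^0(B,J)$ and $\pi_*\operatorname{ad}E=\mathfrak a$, and $h^0(\operatorname{ad}E|_{X_t})=r$ for all $t$.*

### 3.1. Bundles on the fibers.

A semistable $G$-bundle on a smooth fiber is S-equivalent to a degree zero $T$-bundle. Its *class* in $Y_t/W$ varies holomorphically in families [La, FMW2].

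We will use the following local model. Represent $x_0\in Y_{t_0}$ by a flat unitary $T$-bundle with holonomies $(g_1,g_2)$. Let $L$ be their connected centralizer, so that
$$\mathfrak l=\mathfrak h\oplus\bigoplus_{\alpha(x_0)=0}\mathfrak g_\alpha.$$
On nearby fibers consider the bundles with holonomies
$$(g_1,\ g_2\exp a),\qquad a\in\mathfrak l\ \text{small}.\tag{3.1.1}$$
At $a=0$ the Kodaira–Spencer map $\mathfrak l\to H^1(\operatorname{ad})$ is an isomorphism, so this family is complete near $a=0$. It contains every semistable bundle of class $x_0$, for arbitrarily small $a$. Its class map is the adjoint quotient of $\mathfrak l$ followed by a finite map. In particular the class map has equidimensional fibers.

A general $G$-bundle on a nodal fiber is trivial on the normalization and is glued by a regular semisimple element. Such a bundle is a degree zero $T$-bundle with $H^1(\operatorname{ad})=H^1(\mathcal O)\otimes\mathfrak h$. Hence all its small deformations, including those to nearby fibers, are $T$-bundles parametrized by $Y$.

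### 3.2. The section attached to a bundle.

We view $X$ as the relative compactified Jacobian of $\pi$, and use the corresponding Fourier–Mukai equivalence [Br]. Let $E$ be a $G$-bundle of charge $k$, semistable on the general fiber. The transform of $\operatorname{ad}E$ is locally a complex given by one square matrix. Let $D(E)$ be the divisor of its determinant. It is the support of the transform, its formation commutes with base change, and by Riemann–Roch
$$D(E)\sim(\dim G)S_0+2hkF.\tag{3.2.1}$$

The bundle $\operatorname{ad}E|_{X_t}$ is an iterated extension of degree zero line bundles if and only if $D(E)\cap X_t$ is a finite set of smooth points of $X_t$. If $E|_{X_t}$ has class $x$, that intersection is $r[0]+\sum_\alpha[\alpha(x)]$.

**(3.2.2) Lemma.** *There is a non-zero $s\in\mathbf A$ which gives the class of $E$ on the general fiber, and such that $D(E)=C_s+rS_0$.*

**Proof.** We first work near a point $t_0\in B$. Let $U$ be a small ball in a smooth chart, through $E|_{X_{t_0}}$, of the stack of $G$-bundles on the fibers of $\pi$. The map $U\to B$ is a submersion. Over a small disc around $t_0$, the bundle $E$ is induced by a section of it. For the family over $U$, choose an equation $\delta$ of $D-rS_0$. It is a section of the pull-back of $\mathcal O_X(|\Phi|S_0)$.

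Remove from $U$ the closures of the following three loci.

(i) The unstable bundles on smooth fibers.

(ii) The semistable bundles on smooth fibers whose class is a non-free orbit of $\mathbf C^*$ on $\operatorname{Spec}R$.

(iii) The bundles on a nodal fiber which are not general in the sense of (3.1).

Each locus has codimension at least two. For (i), a Harder–Narasimhan stratum has codimension equal to the degree of the nilradical of its parabolic. The determinant of the nilradical is a sum of fundamental weights with coefficients at least $2$, and each of these weights has positive integral degree. For (ii), every prime is coprime to at least two of the $a_i$, and the class map is equidimensional. For (iii) the claim is clear. So what is left is a simply connected open set $U'$.

On $U'$ the class is a holomorphic map to $\operatorname{Proj}R$. Its lifts $s$ to $\operatorname{Spec}R$ which satisfy $s(\Theta)=\delta$ form an unramified cyclic covering of $U'$ of degree $2h$. Choose a section of this covering. By Hartogs' theorem it extends to a holomorphic map $U\to\operatorname{Spec}R$. By continuity the extension satisfies $s(\Theta)=\delta$, and lifts the class of every semistable bundle on a smooth fiber.

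Now fix a global equation $\delta$ of $D(E)-rS_0$. By (3.2.1) and the above, $\mathcal C$ has local sections $s$ which lift the class of $E$ on the general fiber and satisfy $s(\Theta)=\delta$. Over a connected open set, any two of them differ by a $2h$-th root of unity. So they form a locally constant sheaf of finite sets on $B$. Since $B$ is simply connected, this sheaf has a global section. **q.e.d.**

### 3.3. The locus to be discarded.

**(3.3.1) Lemma.** *The fibers of the map $E\mapsto D(E)$ on $\mathcal M$ have dimension at most $n$.*

**Proof.** It suffices to show that they are isotropic. Let $S$ be a smooth variety parametrizing stable bundles with a fixed divisor $D$, and let $\bar S$ be a smooth projective compactification.

The transform of the family of adjoint bundles is supported on $S\times D$. Extend its class in $K$-theory to a class $\mathcal F$ supported on $\bar S\times D$, and let $\mathcal V$ be the inverse transform of $\mathcal F$. Up to a constant, the pull-back of $\mu(\sigma)$ to $S$ is the restriction of the holomorphic two-form
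$$p_*\big(\operatorname{ch}_2(\mathcal V)\cup\sigma\big)\in H^{2,0}(\bar S),$$
where $p$ is the projection to $\bar S$; see [HL, 10.3].

The cohomological transform preserves the line $\mathbf C\sigma$. By Grothendieck–Riemann–Roch, the class above is therefore a multiple of $p_*(\operatorname{ch}_2(\mathcal F)\cup\sigma)$. This vanishes, because $\sigma$ restricts to zero in $H^2(D,\mathbf C)$. **q.e.d.**

The map $s\mapsto C_s$ is finite on $\mathbf P$, since it pulls back $\mathcal O(1)$ to $\mathcal O(2h)$. Shrink $\mathbf P^0$ so that it is a union of fibers of this map. Let $\mathcal M^0$ be the set of stable bundles with $D(E)=C_s+rS_0$ for some $s\in\mathbf P^0$.

By (1.3.1), (3.2.2) and (3.3.1), the complement of $\mathcal M^0$ is closed of dimension at most $(n-1)+n$. As $\mathcal M$ has pure dimension $2n$, it has measure zero.

For $E\in\mathcal M^0$, let $\rho(E)$ be the section given by (3.2.2). The curve $C_s$ contains no fiber and no node of a fiber. Hence $E$ is semistable on every smooth fiber. On a nodal fiber $E$ is trivial on the normalization, and the adjoint action of its gluing element has the eigenvalue $1$ with multiplicity $r$. So $E$ is general there. Its class on $X_t$ is $x(t)$ for every $t$, and consequently $\rho$ is holomorphic.

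### 3.4. The cohomology of $J$.

Fix $s\in\mathbf P^0$. Choose standard loops around the $e=2n+2r$ branch points. Their monodromies are reflections $s_1,\dots,s_e$ with $s_1\cdots s_e=1$. Let $\gamma_i$ be a root of $s_i$, and set $v_i=s_1\cdots s_{i-1}\gamma_i^\vee$. Consider the complex
$$\Lambda\xrightarrow{\ \partial_0\ }\mathbf Z^e\xrightarrow{\ \partial_1\ }\Lambda,\qquad\partial_0x=(\gamma_i(x))_i,\qquad\partial_1m=\sum m_iv_i.\tag{3.4.1}$$
By (2.3.1), $\partial_0$ is injective and $\partial_1$ has finite cokernel. Let $I$ be the saturation of $\operatorname{Im}\partial_0$, and put
$$\Gamma=\ker\partial_1/I,\qquad u_0=[I:\operatorname{Im}\partial_0],\qquad u_1=[\Lambda:\operatorname{Im}\partial_1].$$
The lattice $\Gamma$ has rank $2n$.

**(3.4.2) Lemma.** *The group $H^0(B,J)$ has order $u_0$, and $H^2(B,J)=0$. The group $H^1(B,J)$ has $u_1$ components, and its identity component is $\Gamma_{\mathbf R}/\Gamma$, where*
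$$\Gamma_{\mathbf R}=H^1(\Sigma,\Lambda_{\mathbf R})^W\cong H^1(B,\mathfrak a).$$

**Proof.** Taking imaginary parts maps $J$ onto the sheaf $\mathcal H$ of equivariant harmonic maps $\Sigma\to\Lambda_{\mathbf R}$. The kernel $J_c$ is the sheaf of locally constant equivariant maps to $T_c=\Lambda_{\mathbf R}/\Lambda$.

We have $\mathcal H=\mathfrak a/(\nu_*\Lambda_{\mathbf R})^W$. By (2.3.1) the two sheaves on the right have cohomology only in degree one. By Hodge theory on $\Sigma$, the map between these groups is an isomorphism. Thus $\mathcal H$ is acyclic, and $H^i(J)=H^i(J_c)$.

Now $J_c$ is the direct image of a local system with fiber $T_c$ on the punctured sphere. Its cohomology groups are the invariants, the parabolic cohomology and the coinvariants. Each $\gamma_i^\vee$ identifies $\mathbf R/\mathbf Z$ with $(s_i-1)T_c$. So these groups are the cohomology of (3.4.1) tensored with $\mathbf R/\mathbf Z$, and the lemma follows. **q.e.d.**

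### 3.5. Proof of Proposition (3.0.1).

Fix $s\in\mathbf P^0$. For an open set $\Delta\subset B$, consider the $G$-bundles on $\pi^{-1}\Delta$ which are semistable on the smooth fibers, general on the nodal ones, and have class $x(t)$ on every $X_t$.

*I. They form a gerbe with band $J$.* Away from the branch points, (3.1) shows that such a bundle is locally the $T$-bundle given by a lift of $x$ to $Y$. Its automorphisms are the holomorphic maps to $T$, because $x(t)$ has trivial stabilizer in $W$.

Near a branch point we use (3.1.1), where now $\mathfrak l=\mathfrak z\oplus\mathfrak{sl}_2$. The bundle is induced by a map $a(t)=(\zeta(t),y(t))$. The section $x$ determines $\zeta$ and $\det y$, and by transversality $\det y$ has a simple zero. Hence $y$ does not vanish, and it is holomorphically conjugate to a companion matrix. This proves local existence and local uniqueness. It also gives $h^0(\operatorname{ad})=r$ on every fiber.

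The automorphisms of this family are the holomorphic maps to $L$ which centralize $a(t)$. The group $L$ is the product of a torus with $SL_2$ or $GL_2$, and the matrices which commute with $y$ are those of the form $f_0+f_1y$. Passing to the eigenvalues $f_0\pm f_1\sqrt{-\det y}$ identifies the sheaf of automorphisms with $J$. The same computation gives $\pi_*\operatorname{ad}E=\mathfrak a$.

Since $H^2(B,J)=0$, the gerbe has global objects, and they form a torsor under $H^1(B,J)$. For such an object $E$ we have $D(E)=C_s+rS_0$. By (3.2.1) its charge is $k$.

*II. They are stable.* Let $\mathfrak q\subset\operatorname{ad}E$ come from a reduction to a maximal parabolic subgroup. Then $c_1(\mathfrak q)\cdot F\le0$.

Suppose equality holds. By (2.3)(c) the root line bundles on a general fiber are pairwise distinct, so there $\mathfrak q$ is a sum of root line bundles and of a subspace of $\mathfrak h$. The sum of the roots occurring in $\mathfrak q$ is then a non-zero weight invariant under monodromy. This contradicts (2.3.1).

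Thus $c_1(\mathfrak q)\cdot F\le-1$. The degrees of subsheaves of $\operatorname{ad}E$ for a fixed polarization are bounded above, so $E$ is stable for $m\gg0$. By (1.3.1) it is stable for all $m\ge m_0$. **q.e.d.**

## 4. Computation of the volume.

Given a $W$-invariant two-form on $\Sigma$, we write $\int_B$ for $|W|^{-1}\int_\Sigma$. The space $\Gamma_{\mathbf R}$ carries the symplectic form
$$\Omega(\xi,\xi')=\int_B(\xi\wedge\xi').$$

### 4.1. The fibers.

**(4.1.1) Proposition.** *The weighted volume of a fiber of $\rho$ with respect to $\Omega^n/n!$ is*
$$\frac{u_1}{u_0}\,\big|\operatorname{Pf}(\Omega|_\Gamma)\big|=\frac{\ell^{\,b/2}}{\det\Lambda}.$$

**Proof.** The left-hand side is the weighted volume by (3.0.1) and (3.4.2). Define a bilinear form on $\mathbf Z^e$ by
$$Q(m,m')=\sum_{i<j}m_im'_j\,(v_i,v_j)+\frac12\sum_im_im'_i\,(v_i,v_i).$$
Its matrix is triangular, with $b$ diagonal entries equal to $\ell$ and the others equal to $1$. Hence $\det Q=\ell^{\,b}$.

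*I. On $\ker\partial_1$ the form $Q$ induces $\pm\Omega$.* Cut $B$ along arcs from the base point to the branch points, so that it becomes a disc. The class of $m$ is represented by $df$, where $f$ maps the disc to $\Lambda_{\mathbf R}$ and the values of $f$ on the two sides of each cut are related by an affine reflection.

We may choose $f$ so that the boundary of the disc runs along the closed polygon with vertices $p_j=\sum_{i\le j}m_iv_i$, the $j$-th branch point going to the midpoint of the $j$-th side. By Stokes' theorem,
$$\int_B(df\wedge df')=\pm\sum_j\Big(\frac{p_{j-1}+p_j}2,\ p'_j-p'_{j-1}\Big)=\pm Q(m,m').$$

*II. The determinant.* We have $\sum_{i<j}\gamma_i(x)v_i=x-s_1\cdots s_{j-1}x$, and $(x,\gamma_j^\vee)=\frac12\gamma_j(x)(v_j,v_j)$. It follows that
$$Q(\partial_0x,m)=(x,\partial_1m).$$
Also $Q(m,m')+Q(m',m)=(\partial_1m,\partial_1m')$, and therefore $Q(m,\partial_0x)=-(x,\partial_1m)$.

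Take a basis of $\mathbf Z^e$ adapted to $I\subset\ker\partial_1$. In this basis $Q$ is block anti-triangular, and its middle block is $\pm\Omega|_\Gamma$. Each of the two corner blocks pairs $I$ with $\mathbf Z^e/\ker\partial_1$, and has determinant $\pm(u_1/u_0)\det\Lambda$. Thus
$$\ell^{\,b}=\operatorname{Pf}(\Omega|_\Gamma)^2\,(u_1/u_0)^2\,(\det\Lambda)^2.$$
**q.e.d.**

### 4.2. The symplectic form.

A tangent vector $v$ to $\mathbf P^0$ at $s$ gives, at an unramified point of $\Sigma$, a variation $\dot x\in\operatorname{Lie}(X_t)\otimes\mathfrak h$. Contracting it with $\sigma$ we get an equivariant $\mathfrak h$-valued one-form
$$\eta_v=\iota_{\dot x}\sigma$$
on the unramified part of $\Sigma$.

Let $E\in\rho^{-1}(s)$. By (3.0.1) the sheaf $R^1\pi_*\operatorname{ad}E$ is locally free. Relative duality and multiplication by $\sigma$ identify it with $\mathfrak a^\vee\otimes K_B=(\nu_*K_\Sigma\otimes\mathfrak h)^W$. The Leray sequence becomes
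$$0\to H^1(B,\mathfrak a)\to H^1(X,\operatorname{ad}E)\to H^0(\Sigma,K_\Sigma\otimes\mathfrak h)^W\to0.$$
Restricting to a general fiber, we see that the second map sends $\tilde v$ to a fixed non-zero multiple of $\eta_{d\rho(\tilde v)}$. Both outer terms have dimension $n$. Hence $\rho$ is a submersion, and $v\mapsto\eta_v$ is an isomorphism from $T_s\mathbf P$ onto the space of equivariant holomorphic one-forms.

**(4.2.1) Lemma.** *The fibers of $\rho$ are Lagrangian. For a vertical vector $\xi\in\Gamma_{\mathbf R}$ and a lift $\tilde v$ of $v$ we have, with a fixed sign,*
$$\mu(\sigma)(\xi,\tilde v)=\pm\int_B(\xi\wedge\eta_v).$$

**Proof.** Vertical vectors are represented by $(0,1)$-forms pulled back from $B$, and the product of two such forms is zero. This gives the first statement.

The vector $\xi$ corresponds to the Dolbeault class of $2\pi i\,\xi^{0,1}$. Both sides of the formula depend only on that class. So we may replace $\xi^{0,1}$ by a form supported away from the branch points and the nodal fibers, and integrate first along the fibers.

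On such a fiber only the $\mathfrak h$-component of $\tilde v$ contributes. It is the $(0,1)$-part of $2\pi i\,\xi'$, where $\xi'$ is the real harmonic form which describes the motion of the flat unitary $T$-bundle $x$ with velocity $\dot x$. By Abel's theorem, $\int_{X_t}\xi'\wedge dz=\pm dz(\dot x)$. The two factors $2\pi i$ cancel the factor $-1/4\pi^2$ in the definition of $\mu$. **q.e.d.**

Choose a basis $e_1,\dots,e_n$ of equivariant holomorphic forms with $i\,\Omega(e_j,\bar e_l)=\delta_{jl}$. Write $\eta_v=\sum\zeta_j(v)e_j$ and $y_j=\Omega(\xi,e_j)$. Then $\Omega=i\sum dy_j\wedge d\bar y_j$. Define a positive $(1,1)$-form on $\mathbf P^0$ by
$$\beta=i\sum\zeta_j\wedge\bar\zeta_j,\qquad\text{that is}\qquad\beta(v,\bar v')=-\int_B(\eta_v\wedge\overline{\eta_{v'}}).\tag{4.2.2}$$
By (4.2.1), at each point $\mu(\sigma)=\pm\sum dy_j\wedge\zeta_j$ modulo two-forms on the base. Hence
$$\big(\mu(\sigma)\wedge\overline{\mu(\sigma)}\big)^n=\Omega^n\wedge\beta^n.\tag{4.2.3}$$

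### 4.3. The base.

**(4.3.1) Proposition.** *Set $A=\int_X\sigma\wedge\bar\sigma$. Then*
$$\int_{\mathbf P^0}\beta^n=A^n\prod_ia_i^{-(a_ik-2d_i+1)}.$$

**Proof.** Choose a smooth Hermitian metric on $\mathcal O_X(|\Phi|S_0+2hkF)$. For $s\in\mathbf A\setminus0$ let
$$\psi(s)=\frac1{2hA}\int_X\log\|s(\Theta)\|^2\ \sigma\wedge\bar\sigma.$$
This function is continuous, because $s(\Theta)\ne0$ and the logarithms of the norms of non-zero sections are locally uniformly integrable. It satisfies $\psi(u\cdot s)=\psi(s)+\log|u|^2$. So it defines a continuous metric on $\mathcal O_{\mathbf P}(1)$.

By the Poincaré–Lelong formula, $2hA\cdot\frac i{2\pi}\partial\bar\partial\psi$ is the current obtained by integrating $\sigma\wedge\bar\sigma$ along the curves $C_s$. In particular $\psi$ is plurisubharmonic.

Over $\mathbf P^0$ the branches of $C_s$ are the local sections $t\mapsto\alpha(x(t))$. Under $v$, such a branch moves with velocity $\alpha(\dot x)$, and the contraction of this velocity with $\sigma$ is $\alpha(\eta_v)$. By (0.4) and (4.2.2), the value of the fiber integral on $(v,\bar v')$ is
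$$-\int_B\sum_{\alpha\in\Phi}\alpha(\eta_v)\wedge\overline{\alpha(\eta_{v'})}=2h\,\beta(v,\bar v').$$
Thus on $\mathbf P^0$ the curvature of our metric is $\beta/A$.

Pull back by the standard finite map $\mathbf P^n\to\mathbf P$. The Monge–Ampère measure of a continuous semipositive metric has total mass equal to the degree of the line bundle, and gives no mass to proper subvarieties [BT]. The proposition now follows from (2.2.1). **q.e.d.**

### 4.4. Proof of Theorem (0.2) for $w=0$.

By (1.2.1) we may compute $c$ on the elliptic surface, and by (3.0.1) we may integrate over $\mathcal M^0$. Restoring the factor $|Z|$, we get from (4.2.3), (4.1.1) and (4.3.1)
$$\int_{\mathcal M}\big(\mu(\sigma)\wedge\overline{\mu(\sigma)}\big)^n=|Z|\cdot n!\,\frac{\ell^{\,b/2}}{\det\Lambda}\cdot A^n\prod_ia_i^{-(a_ik-2d_i+1)}.$$
Since $\det\Lambda=|Z|\,\ell^{r_s}$, Formula (1.1.1) gives $c=c_G(k)$. The second form of the theorem follows, because every non-zero self-dual harmonic form is a multiple of a Kähler form. **q.e.d.**

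## 5. Non-zero flux.

### 5.1. Twisted bundles.

The group $Z$ has at most two generators, so $w=w_1\otimes z_1+w_2\otimes z_2$ with $w_i\in H^2(X,\mathbf Z)$. The orthogonal complement of $w_1,w_2$ has rank at least $20$, and is degenerate or indefinite. So it contains a primitive isotropic vector. All primitive isotropic vectors of the $K3$ lattice are equivalent. By (1.2.1) we may therefore work on the surface of (1.3), and assume that $w$ vanishes on the fibers of $\pi$.

Cover $B$ by discs $\Delta_a$ whose intersections are contractible and contain no critical value. A $Z$-gerbe of class $w$ is trivial on each $\pi^{-1}\Delta_a$, and the trivializations differ by $Z$-torsors $z_{ab}$.

A $G/Z$-bundle of flux $w$ lifts to a twisted $G$-bundle. This consists of $G$-bundles $E_a$ on $\pi^{-1}\Delta_a$ and isomorphisms $E_a\cong E_b\otimes z_{ab}$ compatible with the gerbe. As before, the lift is unique up to isomorphism and has $|Z|$ times as many automorphisms.

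### 5.2. The twisted cone.

Tensoring with $z_{ab}$ translates $Y$ by a section $u+\tau v$, where $u$ and $v$ are coweights. This translation commutes with $W$ and leaves every $\alpha(x)$ unchanged. It lifts to a graded automorphism of $R$, given in degree $j$ by
$$\varphi(x)\mapsto e^{2\pi ij(v,x)}\varphi(x+u+\tau v).$$
This automorphism multiplies $\Theta$ by a unit. Rescale it, using the grading, to an automorphism $g_{ab}$ which fixes $\Theta$. Then $g_{ab}$ has finite order, and $g_{ab}g_{bc}g_{ca}$ acts through the grading by a $2h$-th root of unity.

Let $2hk$ be an integer, and let $f_{ab}$ be $2h$-th roots of the transition functions of $\mathcal O_B(-2hk)$. We have $H^2(B,\mathbf Z/2h)=\mathbf Z/2h$. Hence, for $k$ in exactly one class modulo $\mathbf Z$, the roots can be chosen so that the maps $f_{ab}^{\,j}g_{ab}$ on $R_j$ satisfy the cocycle condition. For these $k$ they glue the local copies of $R$ to a graded algebra, whose spectrum $\mathcal C^w$ replaces $\mathcal C$. Let $N_j^w$ be the dual of its bundle of degree $j$ indecomposables.

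**(5.2.1) Lemma.** *We have $\chi(N_j^w)=\sum_{a_i=j}(a_ik-2d_i+1)$, and $N_j^w$ is globally generated for $k\gg0$. Lemma (2.3.1) holds for general sections of $\mathcal C^w$.*

**Proof.** Since $g_{ab}$ has finite order, its determinant on $V_j$ is a root of unity. So it does not contribute to the degree of $N_j^w$, and this gives the first statement. Replacing $k$ by $k+1$ twists $N_j^w$ by $\mathcal O_B(j)$, which gives the second.

The automorphism $g_{ab}$ preserves the divisors of the two products of theta functions used in (2.3.1). So it multiplies them by roots of unity, and the numbers of branch points are given by the same formulae. The argument on monodromy used only elements of the root lattice, and these are unchanged by the translations. **q.e.d.**

### 5.3. Proof of Theorem (0.2).

Take $k\gg0$ in the class found in (5.2). For a general section of $\mathcal C^w$, the curves $C_s$ and $\Sigma$, the sheaf $J$ and the forms $\eta_v$ are globally defined, because none of them is changed by the translations.

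The local arguments of (3.5) apply to the bundles $E_a$. They show that the twisted bundles with given general spectral data form a gerbe with band $J$. By (3.4.2) such bundles exist, and by (3.2.1) they have charge $k$. The charge of a bundle of flux $w$ is determined modulo $\mathbf Z$, so the class found in (5.2) contains all the charges that occur.

The local part of (3.2.2) also applies to the $E_a$. Its global part then yields a section of $\mathcal C^w$. Lemma (3.3.1), the proof of stability, and §4 involve only the adjoint bundle and the objects $C_s$, $\Sigma$, $J$, $\eta_v$. By (5.2.1) the dimension and degree of $\mathbf P$, and the number $b$, are given by the same formulae as before. The computation in (4.4) therefore gives $c=c_G(k)$. There are finitely many fluxes, so one $k_0$ serves for all of them. **q.e.d.**
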